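\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks, linkcolor=black, citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\HSC}{\operatorname{HSC}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Nonpositively curved pluriclosed metrics]{Pluriclosed Metrics of Nonpositive Holomorphic Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
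A compact complex manifold with a pluriclosed metric of nonpositive holomorphic sectional curvature is shown to be K\"ahler, with nef canonical bundle. Its universal cover splits off a flat factor isometrically, and the complementary dimension is the numerical dimension of the canonical bundle. In particular, the canonical bundle is ample if the curvature is negative at a single point. This proves the quasi-negative conjecture of Yang--Zheng for pluriclosed metrics, with no K\"ahler or hyperbolicity assumption on the manifold.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian metric $\omega$, and let $R$ be the curvature of the Chern connection. The \textit{holomorphic sectional curvature}
$$\HSC_{\omega}(v) \ := \ \frac{1}{|v|^4}\, R(v,\bar v,v,\bar v), \hspace{1cm} 0\neq v \in T^{1,0}X,$$
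is \textit{quasi-negative} if it is nonpositive everywhere and negative in all directions at some point. For K\"ahler metrics, this condition forces the canonical bundle $K_X$ to be ample, by the work of Wu--Yau \cite{WY1,WY2}, Tosatti--Yang \cite{TY} and Diverio--Trapani \cite{DT}. Yang--Zheng \cite[Conjecture 1.1]{YZ} conjectured that $K_X$ is ample on any compact complex manifold that (a) is Kobayashi hyperbolic, (b) has a Hermitian metric of quasi-negative holomorphic sectional curvature, or (c) has a Hermitian metric with $\HSC_\omega<0$.

Broder--Stanfield \cite{BS} proved (c) when $X$ is K\"ahler and $\omega$ is \textit{pluriclosed}, that is, $\ddb\omega=0$. They proposed to remove the K\"ahler assumption by a geometric flow, as Lee--Streets \cite{LS} had done under a stronger curvature condition. Parts (a) and (c) have since been settled by variational arguments on holomorphic discs, on K\"ahler manifolds in \cite{OpenAI} (see also \cite{LSWZ}) and in general by Qin--Tian \cite{QT2}. For a Hermitian metric with $\HSC_\omega\leq 0$ on a K\"ahler manifold, Tang \cite{Tang} showed that $K_X$ is nef. Wan \cite{Wan} proved (b) when $X$ is K\"ahler or in the Fujiki class $\mathcal{C}$.

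What is left of the conjecture is part (b) on manifolds not known to be K\"ahler. Here the Ahlfors--Schwarz lemma gives no bound on holomorphic discs, and there is no K\"ahler metric to serve as the source in a Chern--Lu formula. Our first main theorem settles this case for pluriclosed metrics.

\subsection*{Theorem 1.1}
A compact complex manifold with a pluriclosed metric of quasi-negative holomorphic sectional curvature is projective, and its canonical bundle is ample.\\

We deduce Theorem 1.1 from a structure theorem that needs no negativity at any point. A metric is \textit{plurinegative} if $\ddb\omega$ is nonpositive on every complex $2$--plane, so pluriclosed metrics are plurinegative. The numerical dimension $\operatorname{nd}(K_X)$ of a nef canonical bundle is the largest $m$ with $c_1(K_X)^m\neq 0$ in $H^{2m}(X,\R)$.

\subsection*{Theorem 1.2}
Let $X$ be a compact complex manifold of dimension $n$ with a plurinegative metric $\omega$ such that $\HSC_\omega\leq 0$. Then:
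\begin{itemize}
\item[(i)] $X$ admits a K\"ahler metric, $K_X$ is nef, and $\omega$ is pluriclosed.
\item[(ii)] The universal cover of $(X,\omega)$ is holomorphically isometric to a product $\C^k\times M$, where $\C^k$ is flat and $k=n-\operatorname{nd}(K_X)$.
\item[(iii)] If $k=0$, then $X$ is projective and $K_X$ is ample.
\end{itemize}

\medskip

Thus a Euclidean factor is the only obstruction to ampleness. For K\"ahler metrics $\omega$, the structure of such manifolds was studied by Heier--Lu--Wong--Zheng \cite{HLWZ} and in the recent preprints \cite{P1,P2}. The content of Theorem 1.2 is that neither the metric nor the manifold is assumed to be K\"ahler.

\subsection*{Corollary 1.3}
On a compact non-K\"ahler manifold, every pluriclosed metric has positive holomorphic sectional curvature in some direction. A compact pluriclosed manifold with $\HSC_\omega\leq0$ has ample canonical bundle if its fundamental group is finite or its Euler characteristic is nonzero.\\

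The main step is a strong maximum principle for flat entire curves. We single out a closed set of \textit{null directions}, along which the torsion vanishes, and show that the recurrent ones remain null under Chern parallel transport (Theorem 4.1). To do so, we solve one implicit time step of the pluriclosed flow of Streets--Tian \cite{ST}. We then minimize the area of large discs in the new metric, with a small reward for moving the boundary away from the null directions. The flow equation cancels the main term in the second variation of area. This forces the minimizers to be asymptotically null right up to the boundary, where the reward gives a contradiction. A Schwarz lemma transverse to the resulting flat distribution (Proposition 5.2) then gives the positivity of $K_X$.

Several tools are borrowed. The variation of an extremal disc along a holomorphic frame that is unitary on the boundary, the regularity of extremal discs by radial comparison, and the use of the frame determinant to bound a volume form come from \cite{OpenAI,LSWZ,QT1,QT2}. Lemmas 3.1 and 3.2 and Proposition 5.2 adapt these arguments. The barrier in Theorem 4.1 is modeled on the propagation of maxima for degenerate elliptic operators \cite{Bony}. The construction of a K\"ahler current in Section 5 follows Chiose \cite{Chiose2}, Popovici \cite{Popovici} and Nguyen \cite{Nguyen}. The sign of $\ddb\omega$ is essential to our method, and we do not prove part (b) of the conjecture for arbitrary Hermitian metrics.

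\section{The Null Directions}

From now on $(X,\omega)$ satisfies the hypotheses of Theorem 1.2. We write $h=\langle\cdot,\cdot\rangle$ for the metric and identify Hermitian metrics with their $(1,1)$--forms. Norms refer to $h$ unless a subscript says otherwise. For a real $(1,1)$--form $\beta=\ii\,\beta_{i\bar j}dz^i\wedge d\bar z^j$, put $\beta[v]:=\beta_{i\bar j}v^i\bar v^j$. The torsion and curvature of the Chern connection $\nabla$ are
$$T_{ik}^p h_{p\bar\ell}=\partial_ih_{k\bar\ell}-\partial_kh_{i\bar\ell},\hspace{1cm} R_{i\bar jk\bar\ell}=-\partial_i\partial_{\bar j}h_{k\bar\ell}+h^{p\bar q}\partial_ih_{k\bar q}\,\partial_{\bar j}h_{p\bar\ell}.$$
They satisfy
\begin{gather}
R(w,\bar y,v,\bar x)-R(v,\bar y,w,\bar x)=\langle(\nabla_{\bar y}T)(v,w),x\rangle, \label{Bianchi}\\
R(v,\bar v,w,\bar w)+R(w,\bar w,v,\bar v)-2\Re R(w,\bar v,v,\bar w)\geq|T(v,w)|^2. \label{Plurineg}
\end{gather}
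The first line is the Bianchi identity. In the second, the left side minus the right side is the component of $-\ddb\omega$ on $v\wedge w$ (cf.\ \cite[Lemma 2.3]{BS}).

For a Hermitian metric $g$, set
$$\theta_g:=\ddb\log\det g,\hspace{1cm}\eta_g:=g^{p\bar q}(\partial_ig_{p\bar q}-\partial_pg_{i\bar q})\,dz^i.$$
Thus $\theta_g$ represents $2\pi c_1(K_X)$, and $\eta_g(v)$ is the trace of $T^g(v,\cdot)$. We abbreviate $\theta=\theta_h$ and $\eta=\eta_h$. For a $(1,0)$--form $a$, let $\cD a$ be the real $(1,1)$--form with components $\partial_{\bar j}a_i+\partial_i\overline{a_j}$. It is the $(1,1)$--part of an exact real form. For real functions $u$ we have $\cD(\partial u)=2\ddb u$ and $\cD(\ii\,\partial u)=0$. Finally, define
$$q(v):=-R(v,\bar v,v,\bar v)\geq0,\qquad P_v(w):=-\Re R(w,\bar v,v,\bar w),\qquad \Psi:=\theta-\tfrac12\cD\eta.$$
By \eqref{Bianchi}, the Hermitian form $P_v$ has trace $\Psi[v]$.

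\subsection*{Lemma 2.1}
There are constants $C_0,C>0$ such that $\nu(v):=\Psi[v]+C_0\sqrt{q(v)}$ satisfies
$$\sqrt{q(v)}+|T(v,\cdot)|^2+|P_v| \ \leq \ C\,\nu(v)\hspace{1cm}\text{for all } v\in T^{1,0}X.$$

\begin{proof}
The average of $q(v+\lambda w)$ over $|\lambda|=r$ is $q(v)-r^2S+r^4q(w)$, where
$$S=R(v,\bar v,w,\bar w)+R(w,\bar w,v,\bar v)+2\Re R(w,\bar v,v,\bar w).$$
This is nonnegative for all $r$, so $S\leq2\sqrt{q(v)q(w)}$. By \eqref{Plurineg}, $S\geq|T(v,w)|^2-4P_v(w)$. Hence, for some $A>0$,
$$P_v(w)+A\sqrt{q(v)}\,|w|^2 \ \geq \ \tfrac14|T(v,w)|^2.$$
The left side is therefore a nonnegative Hermitian form in $w$, and is bounded by its trace $\Psi[v]+nA\sqrt{q(v)}$. Take $C_0=nA+1$.
\end{proof}

A \textit{disc} is a holomorphic map $f:\D\to X$ from the unit disc. We write $f_r(z)=f(rz)$ and $\nabla f'=\nabla_{\partial_z}f'$. Let $dA$ be Lebesgue measure divided by $\pi$, let $\av_r$ denote the average over $|z|=r$, and put $G(z)=\log|z|^{-2}$. Jensen's formula reads $\int_\D Gu_{z\bar z}\,dA=\av_1u-u(0)$. Define
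$$\cA_\beta(f):=\int_\D\beta[f']\,dA,\qquad \cG_\beta(f):=\int_\D G\,\beta[f']\,dA,\qquad \cE(f):=\cA_h(f)-|f'(0)|^2.$$
The Chern--Lu formula for a curve is
\begin{equation}\label{ChernLu}
(|f'|^2)_{z\bar z}=|\nabla f'|^2+q(f').
\end{equation}
It shows that $|f'|^2$ and $\log|f'|^2$ are subharmonic, and that $X$ has no rational curves.

\subsection*{Lemma 2.2}
Let $f$ be a disc of finite area. Then, for $0<t\leq1$,
\begin{align}
\int_\D(1-|z|^2)^2\left(|\nabla f'|^2+q(f')\right)dA &\leq 2\,\cE(f), \label{E1}\\
\int_\D\sqrt{q(f')}\,dA &\leq C\left(\cE(f)+t|f'(0)|^2+\sqrt{\cE(f)/t}\right), \label{E2}\\
\int_\D\left(G|\nabla f'|+|z|^{-1}|f'|\right)dA &\leq C\sqrt{\cA_h(f)}, \label{E3}\\
0\leq\int_\D G\,\nu(f')\,dA &\leq \cG_\theta(f)+C\sqrt{\cA_h(f)}. \label{E4}
\end{align}

\begin{proof}
Let $W=G-1+|z|^2\geq\frac12(1-|z|^2)^2$. Integrating Jensen's formula in the radius and using \eqref{ChernLu} gives
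$$\cE(f)=\int_\D W\left(|\nabla f'|^2+q(f')\right)dA,$$
and hence \eqref{E1}. For \eqref{E2}, apply Cauchy--Schwarz on $\{|z|<1-t\}$, where $\int W^{-1}dA\leq C/t$. On the remaining annulus $\sqrt{q(f')}\leq C|f'|^2$, and the area there is at most $\cA_h(f)-(1-t)^2|f'(0)|^2$.

Since $G^2/W$ is integrable, Cauchy--Schwarz bounds the integrals of $G|\nabla f'|$ and $G\sqrt{q(f')}$ by $C\sqrt{\cA_h(f)}$. The same bound holds for $|f'|/|z|$ because $\av_r|f'|$ increases with $r$. This proves \eqref{E3}. Integration by parts, first for $f_r$, gives $\cG_{\cD\eta}(f)=2\Re\int_\D\bar z^{-1}\eta(f')\,dA$. Now \eqref{E4} follows from the definition of $\nu$.
\end{proof}

Let $SX\subset T^{1,0}X$ be the unit sphere bundle. For $w\in T^{1,0}X$, write $w^H$ for its complexified horizontal lift, and let $Z$ be the vector field $Z_v=v^H$. The real field $Z+\bar Z$ generates the geodesic flow of the Chern connection.

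\subsection*{Definition 2.3}
The set of \textit{null directions} is $\Sigma:=\{v\in SX:\nu(v)=0\}$. A \textit{null measure} is a probability measure on $SX$ that is supported in $\Sigma$ and invariant under both the geodesic flow and multiplication by unit complex numbers.

\subsection*{Lemma 2.4}
Let $\mu$ be a null measure. For each $v\in\operatorname{supp}\mu$ there is a holomorphic map $\ell_v:\C\to X$, depending continuously on $v$, with
$$\ell_v'(0)=v,\qquad \nabla\ell_v'=0,\qquad\theta[\ell_v']=0.$$
For each $z\in\C$, the map $v\mapsto\ell_v'(z)$ preserves $\mu$. Moreover, $\int\cD a[v]\,d\mu(v)=0$ for every smooth $(1,0)$--form $a$.

\begin{proof}
The flows of $Z_1=Z+\bar Z$ and $Z_2=\ii(Z-\bar Z)$ preserve $\mu$ and its support. On the support, $T(v,\cdot)=0$ and $P_v=0$ by Lemma 2.1. Differentiating the first equation along both flows gives $(\nabla_{\bar v}T)(v,\cdot)=0$. By \eqref{Bianchi}, $R(v,\bar v,\cdot,\cdot)=0$ there, and so $\theta[v]=0$.

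The horizontal part of $[Z_1,Z_2]$ is a multiple of $T(v,\bar v)=0$, and the vertical part is a multiple of $R(v,\bar v)v$. The bracket thus vanishes on the invariant set $\operatorname{supp}\mu$, so the two flows commute on it. Let $\ell_v$ be the projection to $X$ of the orbit of $v$ under this action of $\C$. Then $\ell_v$ is holomorphic and $\ell_v'$ is the orbit itself. By invariance and Stokes' theorem,
$$L^2\int\cD a[v]\,d\mu=\int\cA_{\cD a}\left(\ell_v(L\,\cdot)\right)d\mu=O(L)\qquad\text{as }L\to\infty,$$
which proves the last claim.
\end{proof}

\section{Extremal Discs}

Fix a smooth embedding $\iota:X\to\R^N$. If $f$ has finite area, then $\iota f\in W^{1,2}(\D)$, so $f$ has boundary values in $L^2(\partial\D)$. We call a disc \textit{regular} if $\sup_{r<1}\av_r|f'|^2<\infty$. In that case $|f'|^2\leq C/(1-|z|)$ by subharmonicity. A regular disc is therefore of class $W^{1,3}$, and continuous on $\overline\D$.

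\subsection*{Lemma 3.1}
Let $g$ be a Hermitian metric. On the set of all discs of finite area, or of those with a prescribed center $f(0)$, consider
$$\cF(f)=\cA_g(f)+b(f'(0))+c\,\cG_\theta(f)+B(\iota f|_{\partial\D}),$$
where $b$ is smooth, $c\in\R$, and $B$ is Lipschitz on $L^2(\partial\D,\R^N)$. Suppose that $\cF(f)\to\infty$ as $\cA_h(f)\to\infty$. Then $\cF$ has a minimizer $f$, and $f$ is regular.

Suppose further that $g\geq h/3$, $c=0$, $B$ is $\Lambda$--Lipschitz, and $|b(rf'(0))-b(f'(0))|\leq\Lambda^2(1-r)$ for $0<r<1$. Then $\sup_r\av_r|f'|^2\leq C\Lambda^2$, where $C$ depends only on $h$ and $\iota$.

\begin{proof}
A minimizing sequence has bounded area, and $|f'(z)|^2\leq\cA_h(f)/(1-|z|)^2$. Hence a subsequence converges locally uniformly and weakly in $W^{1,2}$. The boundary values converge in $L^2$ by compactness of the trace map. The terms $\cG_\theta$ converge because $G$ vanishes on $\partial\D$, and $\cA_g$ is lower semicontinuous. So the limit $f$ is a minimizer.

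Put $a(r)=\cA_h(f)-\cA_h(f_r)$ for $r\geq\frac12$. Then
$$\|\iota f-\iota f_r\|_{L^2(\partial\D)}\leq C\sqrt{(1-r)a(r)},\qquad|\cG_\theta(f)-\cG_\theta(f_r)|\leq C(1-r)\cA_h(f).$$
The inequality $\cF(f)\leq\cF(f_r)$ gives
$$a(r)\leq C\Lambda^2(1-r)+C\Lambda\sqrt{(1-r)a(r)}$$
for some $\Lambda$, and with the given $\Lambda$ under the further assumptions. Thus $a(r)\leq C\Lambda^2(1-r)$. On the other hand, $a(r)\geq(1-r^2)\av_r|f'|^2$ by subharmonicity.
\end{proof}

We use two standard facts about a disc $f$ of class $W^{1,3}$.
\begin{itemize}
\item[(a)] If $E\to X$ is a Hermitian holomorphic bundle, then $f^*E$ has a $W^{1,3}$ frame over $\overline\D$ that is holomorphic in $\D$ and unitary on $\partial\D$. This is the Wiener--Hopf factorization of the Gram matrix of any holomorphic frame \cite{CG}; see \cite{LSWZ} for this formulation.
\item[(b)] The discs of class $W^{1,3}$ form a complex Banach manifold, whose tangent space at $f$ consists of the $W^{1,3}$ holomorphic sections of $f^*T^{1,0}X$ \cite[Theorem 1.1]{Forstneric}. Evaluation at $0$ is a holomorphic submersion, by (a).
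\end{itemize}
A frame $s_1,\dots,s_n$ as in (a) for $(T^{1,0}X,g)$ will be called a \textit{$g$--frame}. By (b), there are holomorphic families of discs $F_j(\cdot,w)$, for small $w\in\C$, with
$$F_j(\cdot,0)=f,\qquad F_j(0,w)=f(0),\qquad\partial_wF_j(\cdot,0)=J_j:=zs_j.$$
For a functional $\cF$ on discs, put $\square\cF:=\sum_j\partial_w\partial_{\bar w}\cF(F_j(\cdot,w))|_{w=0}$. The functionals below are smooth on the Banach manifold in (b) and may be differentiated under the integral sign. At a minimizer, $\square\cF\geq0$. Define
$$\varrho(g):=\theta_g-\cD\eta_g,$$
which is minus the $(1,1)$--part of the Bismut Ricci form of $g$.

\subsection*{Lemma 3.2}
Let $g$ be plurinegative, let $f$ be a regular disc with a $g$--frame, and let $\varphi\in\mathcal{C}^\infty(X,\R)$. Then
$$\square\cA_g\leq n+\cA_{\varrho(g)}(f),\hspace{1cm}\square\left(\cG_\theta+\av_1(\varphi\circ f)\right)=\av_1\left(\tr_g(\theta+\ddb\varphi)\circ f\right).$$

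\begin{proof}
Let $\gamma=F_j^*g$. Plurinegativity and the definition of the torsion give
\begin{gather*}
\partial_w\partial_{\bar w}\gamma_{z\bar z}+\partial_z\partial_{\bar z}\gamma_{w\bar w}\leq2\Re\partial_{\bar z}\partial_w\gamma_{z\bar w},\\
\partial_z\gamma_{w\bar w}-\partial_w\gamma_{z\bar w}=\langle T^g(\partial_zF_j,\partial_wF_j),\partial_wF_j\rangle_g.
\end{gather*}
Hence, at $w=0$,
$$\partial_w\partial_{\bar w}\gamma_{z\bar z} \ \leq \ (|J_j|_g^2)_{z\bar z}-2\Re\partial_{\bar z}\langle T^g(f',J_j),J_j\rangle_g.$$
Let $\Gamma=(\langle J_i,J_j\rangle_g)$, and set
$$u=\tr\Gamma-n-\log\det\Gamma\geq0,\qquad e=\sum_j\langle T^g(f',J_j),J_j\rangle_g-\eta_g(f').$$
The function $\log\det\Gamma-n\log|z|^2$ is smooth in $\D$, and its $\partial_z\partial_{\bar z}$ equals $\theta_g[f']$. Sum over $j$ and integrate over $|z|<r$. By Stokes' theorem, the right side becomes
$$n+\cA_{\varrho(g)}(f_r)+\frac r2\frac{d}{dr}\av_ru-2\Re\av_r(ze).$$
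As $r\to1$, the matrix $\Gamma$ tends uniformly to the identity. So $|e|=o(1)|f'|$, and the last term tends to zero by regularity. Also $0\leq\av_ru\to0$, so $\frac{d}{dr}\av_ru\leq0$ along some sequence $r\to1$. This proves the inequality.

Since $\theta$ is closed, $\partial_w\partial_{\bar w}(F_j^*\theta)_{z\bar z}=(\theta[J_j])_{z\bar z}$ at $w=0$. The second formula follows from Jensen's formula and $J_j(0)=0$.
\end{proof}

The next lemma produces a metric for which $\cA_{\varrho(g)}$ is expressed through the areas themselves. For $\varepsilon=0$, the equation is an implicit Euler step of the pluriclosed flow.

\subsection*{Lemma 3.3}
For all sufficiently small $\tau>0$ and all $0\leq\varepsilon\leq\tau$, there is a smooth plurinegative metric $g=h+(\tau+\varepsilon)\theta+\cD a$ with $|g-h|\leq C\tau$ and
\begin{equation}\label{Aux}
g=h+\tau\varrho(g)+\varepsilon\Psi.
\end{equation}

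\begin{proof}
Any $g$ of this form has $\partial\bar\partial g=\partial\bar\partial h$. For $g=h+t\theta+\cD a$, put
$$\mathcal{N}(a,t)=\tfrac12\partial\log\frac{\det g}{\det h}-\eta_g+\ii\,\partial\Im d_a,\qquad d_a:=h^{p\bar q}\partial_{\bar q}a_p.$$
Then $\varrho(g)=\theta+\cD\mathcal{N}(a,t)$, so it suffices to solve $a=\tau\mathcal{N}(a,\tau+\varepsilon)-\frac\varepsilon2\eta$. The linearization of $\mathcal{N}$ in $a$ at $(0,0)$ has principal part
$$h^{p\bar q}\partial_p\partial_{\bar q}a_i+\partial_i\overline{d_a}-\tfrac12\partial_i(d_a+\overline{d_a})+\ii\,\partial_i\Im d_a \ = \ h^{p\bar q}\partial_p\partial_{\bar q}a_i.$$
It therefore equals $-\Delta$ up to a first-order operator, where $\Delta\geq0$ is a self-adjoint Laplacian. Rewrite the equation as
$$a=(1+\tau\Delta)^{-1}\left[\tau\left(\mathcal{N}(a,\tau+\varepsilon)+\Delta a\right)-\tfrac\varepsilon2\eta\right].$$
For a large fixed $s$, the map $\mathcal{N}$ is smooth from a neighborhood of the origin in $H^{s+2}\times\R$ to the Sobolev space $H^s$. By the spectral theorem, $\tau(1+\tau\Delta)^{-1}:H^{s+j}\to H^{s+2}$ has norm $O(\tau^{j/2})$ for $j=0,1,2$. Hence the right side is $O(\tau)$ at $a=0$, and has Lipschitz constant $O(\sqrt\tau+r)$ on the ball of radius $r$ in $H^{s+2}$. The contraction principle gives a solution of norm $O(\tau)$, which is smooth by elliptic regularity.
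\end{proof}

\section{Parallel Transport of Null Directions}

This section proves the strong maximum principle described in the introduction.

\subsection*{Theorem 4.1}
Let $v_0$ lie in the support of a null measure. Then the Chern parallel transport of $v_0$ along any path in $X$ lies in $\Sigma$.\\

A $g$--frame is controlled a priori only on $\partial\D$, so we must read the direction of a disc from its boundary values. Embed $SX$ in $\R^{2N}$ by $I(v)=(\iota(x),d\iota(v+\bar v))$ for $v\in S_xX$. Let $\chi\geq0$ be a smooth function of integral one, supported in $(-l,l)$, where $l<1$. For a vector-valued function $u$ on $\partial\D$, a scale $L\geq1$ and an angle $t$, define
$$\mathbf{j}_tu:=\left(\int\chi(x)\,u\big(e^{\ii(t+x/L)}\big)dx,\ -\int\chi'(x)\,u\big(e^{\ii(t+x/L)}\big)dx\right).$$
For a regular disc $f$ with a $g$--frame, put
$$y_t:=\mathbf{j}_t(\iota f),\hspace{1cm}\dot y_{t,j}:=\mathbf{j}_t(d\iota(J_j)).$$
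Thus $\dot y_{t,j}$ is the $w$--derivative of $y_t$ along the family $F_j$. We call $t$ \textit{$\delta$--good} if there are $v\in\Sigma$ and an $h$--unitary basis $w_1,\dots,w_n$ at the base point of $v$ such that
$$|y_t-I(v)|+\sum_j|\dot y_{t,j}-dI_v(w_j^H)|<\delta.$$

\subsection*{Lemma 4.2}
Let $\delta>0$, and fix $\chi$ with $l$ sufficiently small. There is $\kappa\in(0,1)$ with the following property. Consider a sequence of scales $L\to\infty$, metrics $e^{-\kappa}h\leq g\leq e^\kappa h$, and regular discs $f$ with $g$--frames, such that
$$\frac{|f'(0)|}{L}\to1,\qquad\cE(f)+\int_\D\nu(f')\,dA=o(L),\qquad\sup_r\av_r|f'|^2=O(L^2).$$
Then the measure of the set of angles that are not $\delta$--good tends to zero.

\begin{proof}
\textit{Step 1: the frame is almost unitary near the boundary.} Regard $s=(s_1,\dots,s_n)$ as a section of $(f^*T^{1,0}X)^{\oplus n}$, and put
$$u_1=\log\frac{|s|^2}{n},\qquad u_2=-\frac1n\log\det\left(\langle s_i,s_j\rangle\right).$$
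Both functions are continuous on $\overline\D$ and at most $\kappa$ on $\partial\D$. We claim that each satisfies
\begin{equation}\label{Div}
u_{z\bar z}\geq-C\nu(f')+\Re\partial_{\bar z}b\qquad\text{for some $b$ with }|b|^2\leq C\nu(f').
\end{equation}
For $u_2$, this follows from $-n(u_2)_{z\bar z}=\theta[f']=\Psi[f']+\Re\partial_{\bar z}(\eta(f'))$ and Lemma 2.1. For $u_1$, let $A=T(f',\cdot)$ and $b=\langle As,s\rangle/|s|^2$, and let $\xi$ be the component of $\nabla s$ orthogonal to $s$. The Bochner formula and \eqref{Bianchi} give
\begin{align*}
|s|^2(u_1)_{z\bar z}&=|\xi|^2+\sum_jP_{f'}(s_j)+\Re\langle(\nabla_{\bar z}A)s,s\rangle,\\
|s|^2\,\partial_{\bar z}b&=\langle(\nabla_{\bar z}A)s,s\rangle+\langle As,\xi\rangle.
\end{align*}
So $(u_1)_{z\bar z}\geq\Re\partial_{\bar z}b-|P_{f'}|-\frac14|A|^2$, and Lemma 2.1 gives \eqref{Div}.

Solve $(Y_1)_{z\bar z}=-C\nu(f')$ and $(Y_2)_{z\bar z}=\Re\partial_{\bar z}b$ with zero boundary values. The solutions are continuous on $\overline\D$, since $\nu(f')\in L^{3/2}$ and $b\in L^3$. By the maximum principle, $u\leq\kappa+Y_1+Y_2$. Write $\mathfrak{n}=\int_\D\nu(f')\,dA$. Then $Y_1\geq0$, $\av_rY_1\leq C\mathfrak{n}\log(1/r)$, and $\|dY_2\|^2_{L^2}\leq C\mathfrak{n}$. Therefore
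\begin{equation}\label{Frame}
\av_r(u_i-\kappa)_+\leq C\left((1-r)\mathfrak{n}+\sqrt{(1-r)\mathfrak{n}}\right),\qquad r\geq\tfrac12,\quad i=1,2.
\end{equation}

\textit{Step 2: rescaling.} Let $Q=\{|\Re\zeta|<2,\ 0<\Im\zeta<1\}$. Substitute $z=e^{\ii(t+\zeta/L)}$, and write $f^t(\zeta)=f(z)$. Let $\rho=|f'|^2/|f'(0)|^2$. Since $\log\rho$ is subharmonic and vanishes at $0$,
$$\int_\D(\rho-1-\log\rho)\,dA\leq\frac{\cE(f)}{|f'(0)|^2}=o(1/L).$$
For a nonnegative function of $z$, the mean in $t$ of its integral over $Q$ is at most $CL$ times its integral over $\{e^{-1/L}<|z|<1\}$. Together with \eqref{E1}, \eqref{Frame} and the hypotheses, this shows that the mean in $t$ of
$$e(t):=\int_Q\left((\Im\zeta)^2|\nabla(f^t)'|^2+\nu((f^t)')+(\rho-1-\log\rho)+\sum_{i=1}^2(u_i-\kappa)_+\right)$$
tends to zero. Also, the mean of $m(t):=\int_Q(\Im\zeta)^{-1/2}|(f^t)'|^2$ is bounded.

Suppose that the conclusion fails. Along a subsequence, we can then choose angles $t$ that are not $\delta$--good, with $e(t)\to0$ and $m(t)$ bounded.

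\textit{Step 3: the limit.} The sub-mean value inequality gives $|(f^t)'|\leq C(\Im\zeta)^{-3/4}$ locally on $Q\cup(-2,2)$. So the maps $f^t$ are locally uniformly H\"older continuous there, and a subsequence converges locally uniformly to a map $f^\infty$. Since $e(t)\to0$, the derivative $(f^\infty)'$ is parallel and lies in $\Sigma$. In particular, $f^\infty$ is smooth up to the real axis. As in Lemma 2.4, the bundle $(f^\infty)^*T^{1,0}X$ is flat. Choose a parallel unitary frame $e_1,\dots,e_n$ of it.

The sections $J_j$ are uniformly bounded on the real axis, and $\log_+|J_j|$ is bounded in $L^1(Q)$. Near any point of $Q\cup(-2,2)$, the maps $f^t$ eventually take values in one chart, in which $J_j$ is a holomorphic vector function. For large $C$, the function $\log_+(|J_j|/C)$, computed in the chart and extended by zero below the real axis, is subharmonic. Hence the $J_j$ are locally uniformly bounded on $Q\cup(-2,2)$.

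A bounded holomorphic function $\phi$ and a test function $\xi$ satisfy
$$\left|\int\xi(x)\left(\phi(x+\ii y)-\phi(x)\right)dx\right|\leq y\,\|\phi\|_{L^\infty}\|\xi'\|_{L^1}.$$
For a bounded sequence, therefore, locally uniform convergence in $Q$ implies weak convergence of the boundary values. After passing to a subsequence, $J_j\to\sum_aM_{aj}e_a$ in both senses. The matrix $M$ is holomorphic on $Q$, and $e(t)\to0$ gives
\begin{equation}\label{Matrix}
\tr M^*M\leq ne^\kappa,\qquad\det M^*M\geq e^{-n\kappa}.
\end{equation}

We now specify $\kappa$. When $\kappa=0$, a holomorphic solution of \eqref{Matrix} is unitary and hence constant. By normal families, if $\kappa$ is small, then every solution has boundary values weakly close to a constant unitary matrix $U$. The test functions $\chi\,d\iota(e_a)$ and $\chi'd\iota(e_a)$ are bounded in $\mathcal{C}^1$ in terms of $\chi$ alone. So we can fix $\kappa=\kappa(\delta,\chi)$ such that replacing $M$ by $U$ changes the limits of the $\dot y_{t,j}$ by less than $\delta/2$ in total.

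Put $w_j=\sum_aU_{aj}e_a$ and $v=(f^\infty)'(0)\in\Sigma$. Along the real axis, the derivative of $d\iota(w_j)$ at $0$ is $(\nabla_{v+\bar v}d\iota)(w_j)$. This equals $(\nabla_{w_j}d\iota)(v+\bar v)$ because $T(v,\cdot)=0$, and the latter is the second component of $dI_v(w_j^H)$. Integrating by parts in the definition of $\mathbf{j}_t$, we obtain
$$\lim\Big(|y_t-I(v)|+\sum_j|\dot y_{t,j}-dI_v(w_j^H)|\Big)\leq Cl+\frac\delta2,$$
where $C$ depends only on $h$ and $\iota$. If $Cl<\delta/2$, this contradicts the choice of $t$.
\end{proof}

\subsection*{Proof of Theorem 4.1}
Let $\mu$ be a null measure with $v_0\in\operatorname{supp}\mu$. Suppose that a parallel transport $v_1$ of $v_0$ lies outside $\Sigma$.

\textit{Step 1: the barrier.} Extend the velocity of the path to a smooth family $Y_s+\bar Y_s$, $s\in[0,1]$, of vector fields on $X$, with $Y_s$ of type $(1,0)$. The flow of the horizontal lift carries $v_0$ to $v_1$. Put $c=2+\max|Y_s|^2$. Choose $\psi_1\in\mathcal{C}^\infty(SX,\R)$ with $\psi_1=-1$ on $\Sigma$ and $\psi_1(v_1)=c+2$, and solve the transport equation
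$$\partial_s\psi_s+2\Re\left(Y_s^H\psi_s\right)=c$$
backwards from $s=1$. Then $\psi_0(v_0)=2$. By Cauchy--Schwarz, $\partial_s\psi_s+\sum_j|w_j^H\psi_s|^2\geq2$ for every unitary basis $w_j$.

Using $I$, extend $\psi$ to a smooth compactly supported function on $[0,1]\times\R^{2N}$. Choose $\delta>0$ so small that
\begin{equation}\label{Start}
\psi_s(y)\geq1\qquad\text{if } s\leq\delta\text{ and }|y-I(v_0)|\leq2\delta,
\end{equation}
and that, at every $\delta$--good angle and for all $s$,
\begin{equation}\label{Good}
\psi_1(y_t)\leq0,\qquad\partial_s\psi_s(y_t)+\sum_j|d\psi_s(\dot y_{t,j})|^2\geq1.
\end{equation}
Fix $\chi$ and $\kappa$ as in Lemma 4.2, with $l$ small compared with $\delta$. Then fix $\tau\leq1$ so that the metrics of Lemma 3.3 satisfy $e^{-\kappa}h\leq g\leq e^\kappa h$. For $p>0$, let
$$\Phi(y):=\int_0^1e^{p\psi_s(y)}\,ds.$$
The $J_j$ are $g$--unitary on $\partial\D$, so the derivatives $\partial_wy_t$ and $\partial_w\partial_{\bar w}y_t$ are bounded in terms of $\chi$. Hence $\square\Phi(y_t)$ is bounded independently of the disc, of $L$ and of $t$. Moreover,
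$$\square\Phi(y_t)\geq\int_0^1\Big(p^2\sum_j|d\psi_s(\dot y_{t,j})|^2-C_1p\Big)e^{p\psi_s(y_t)}\,ds,$$
with $C_1$ depending only on $\psi$ and $\chi$. At a $\delta$--good angle, \eqref{Good} and integration in $s$ give $\square\Phi(y_t)\geq(p^2-C_1p)\Phi(y_t)-p$.

Let $U=\{v\in SX:|I(v)-I(v_0)|<\delta\}$, so that $\mu(U)>0$. Fix $p$ so large that
$$\tau(p^2-C_1p)\geq1,\hspace{1cm}c_p:=\delta e^p\mu(U)>p.$$
Then
\begin{equation}\label{Barrier}
\tau\square\Phi(y_t)-\Phi(y_t)\geq-p\qquad\text{at every $\delta$--good angle.}
\end{equation}
In the rest of the proof, constants may depend on all of the data fixed so far.

\textit{Step 2: the extremal disc.} Let $\varepsilon\to0$, and put $L=\varepsilon^{-2}$ and $\lambda=\varepsilon^{5/4}$. Let $g$ solve \eqref{Aux}. Write $\langle\!\langle\,\cdot\,\rangle\!\rangle$ for the mean over the angle $t$. For $v\in\operatorname{supp}\mu$, consider
$$\cF_v(f):=\cA_g(f)-2L\Re\langle f'(0),v\rangle+L^2-\lambda L\,\langle\!\langle\Phi(y_t)\rangle\!\rangle$$
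on the discs of finite area centered at the base point of $v$.

We test this functional on $f(z)=\ell_v(Lz)$. Since $g=h+(\tau+\varepsilon)\theta+\cD a$, Lemma 2.4 shows that the $\mu$--mean of $\cA_g(f)$ is $L^2$. For each $t$, the unit vector $v_t=\ii\, e^{\ii t}\ell_v'(Le^{\ii t})$ has distribution $\mu$, and $|y_t-I(v_t)|\leq Cl\leq\delta$. By \eqref{Start}, the $\mu$--mean of $\Phi(y_t)$ is at least $c_p$. We can therefore choose $v$ with $\inf\cF_v\leq-\lambda Lc_p$.

As $|f'(0)|^2\leq\cA_h(f)$, Lemma 3.1 provides a regular minimizer $f$ of $\cF_v$. The second term of $\cF_v$ is harmonic along the families $F_j$. So Lemma 3.2 and \eqref{Aux} give
$$\tau\lambda L\,\langle\!\langle\square\Phi(y_t)\rangle\!\rangle \ \leq \ \tau n+\tau\cA_{\varrho(g)}(f) \ = \ \tau n+\cA_g(f)-\cA_h(f)-\varepsilon\cA_\Psi(f).$$
We add the inequality $\cF_v(f)\leq-\lambda Lc_p$. The term $\cA_g(f)$ cancels, leaving
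\begin{equation}\label{Key}
\cE(f)+|f'(0)-Lv|^2+\varepsilon\cA_\Psi(f)+\lambda L\,\mathfrak{b} \ \leq \ \tau n,
\end{equation}
where
$$\mathfrak{b}:=c_p+\langle\!\langle\tau\square\Phi(y_t)-\Phi(y_t)\rangle\!\rangle$$
is bounded independently of $\varepsilon$.

\textit{Step 3: the contradiction.} Since $|\cA_\Psi(f)|\leq C(\cE(f)+|f'(0)|^2)$, inequality \eqref{Key} first gives $\cE(f)+|f'(0)-Lv|^2=o(L^2)$. In particular, $|f'(0)|/L\to1$, and $\sup_r\av_r|f'|^2=O(L^2)$ by Lemma 3.1.

Put $x=\cE(f)/L$ and apply \eqref{E2} with $t=x^{1/3}/L$, letting $t\to0$ if $x=0$. This yields
$$\cA_\Psi(f)\geq\int_\D\nu(f')\,dA-CL(x+x^{1/3}).$$
Insert this in \eqref{Key}, divide by $L$, and use Young's inequality. For small $\varepsilon$,
$$\frac x2+\frac\varepsilon L\int_\D\nu(f')\,dA+\varepsilon^{5/4}\,\mathfrak{b} \ \leq \ C\varepsilon^{3/2}.$$
It follows that $x\to0$, that $\int_\D\nu(f')\,dA=o(L)$, and that $\limsup\mathfrak{b}\leq0$. Thus Lemma 4.2 applies to the minimizers. By \eqref{Barrier}, it gives $\liminf\mathfrak{b}\geq c_p-p>0$, a contradiction. \hfill $\Box$

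\medskip

Let $F\subset T^{1,0}X$ be spanned by all parallel transports of vectors in the supports of null measures, with $F=0$ if there are none. Both $F$ and $F^\perp$ are parallel subbundles, and hence holomorphic. Let $k$ be the rank of $F$.

\subsection*{Corollary 4.3}
On the universal cover $\widetilde X$, the bundle $F$ has a parallel unitary frame $E_1,\dots,E_k$. These fields generate a holomorphic isometric action of $\C^k$ that preserves the holomorphic $1$--forms $\pi^a=\langle\cdot,E_a\rangle$. The form $\theta$ is invariant and has $F$ in its kernel.

\begin{proof}
By Theorem 4.1 and Lemma 2.1, $T(u,\cdot)=0$ for $u\in F$. As $F$ is parallel, also $(\nabla_{\bar y}T)(u,\cdot)=0$. So \eqref{Bianchi} gives
\begin{equation}\label{Sym}
R(w,\bar y,u,\bar x)=R(u,\bar y,w,\bar x)\qquad\text{for }u\in F.
\end{equation}
The curvature preserves $F$ and $F^\perp$. By \eqref{Sym} and its conjugate, the left side of \eqref{Sym} thus vanishes if one of $w,y,x$ lies in $F^\perp$, and the restriction of $R$ to $F$ has the K\"ahler symmetries.

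Let $v\in F\cap\Sigma$ and $w\in F$. Since $P_v=0$, we have $R(v,\bar v,\cdot,\cdot)=0$. Hence the nonnegative polynomial $\lambda\mapsto q(w+\lambda v)$ is harmonic, and so constant. Its linear term gives $R(v,\bar w,w,\bar w)=0$, and polarization gives $R(v,\cdot,\cdot,\cdot)=0$ on $F$. Such vectors $v$ span $F$. Therefore both sides of \eqref{Sym} vanish identically, so $F$ is flat and lies in the kernel of $\theta$.

The parallel fields $E_a$ are holomorphic and complete. Since $\nabla E_a=0$ and $T(E_a,\cdot)=0$, the Lie derivatives along $E_a$ and $\bar E_a$ agree with the covariant derivatives. They annihilate every parallel tensor, in particular $E_b$, $\pi^b$ and $h$.
\end{proof}

\section{Proofs of Theorem 1.1 and Theorem 1.2}

If $k=n$, then $\omega$ is a flat K\"ahler metric and Theorem 1.2 is clear. We assume that $m:=n-k\geq1$. For a disc $f$, let $N(f)$ be the squared norm of the $F^\perp$--component of $f'(0)$. The following lemma takes the place of hyperbolicity.

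\subsection*{Lemma 5.1}
There is a constant $C_2$ such that $N(f)\leq C_2$ for every disc satisfying $\cG_\theta(f_r)\leq\log(1+N(f))$ for all $r<1$.

\begin{proof}
Lift $f$ to $\widetilde X$, and translate $f(z)$ by the element $(-\int_0^zf^*\pi^a)_a$ of $\C^k$. By Corollary 4.3, the new disc is tangent to $F^\perp$, and $N(f)$ and $\theta[f']$ are unchanged. So if the lemma fails, there is a sequence of discs tangent to $F^\perp$ that satisfy the hypothesis and have $|f'(0)|\to\infty$.

The function $S(r)=\cG_h(f_r)$ satisfies $S(r)\geq r^2|f'(0)|^2$ and $S'(r)=2\cA_h(f_r)/r$. Once $|f'(0)|>8$, there is $r\in[\frac12,1)$ with $S'(r)\leq S(r)^{3/2}$, for otherwise $S^{-1/2}$ would become negative. Replace $f$ by $f_r$, and write $S=\cG_h(f)\to\infty$. Then $\cA_h(f)\leq S^{3/2}$ and $\cG_\theta(f)\leq\log(1+4S)$. By \eqref{E3} and \eqref{E4},
\begin{equation}\label{Small}
\int_\D\left(G\nu(f')+G|\nabla f'|+|z|^{-1}|f'|\right)dA=o(S).
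\end{equation}

Push the probability measure $S^{-1}G|f'|^2dA$ forward by $f'/|f'|$, and average it under multiplication by unit complex numbers. Let $\mu$ be a weak limit of these measures on $SX$. By \eqref{Small}, it is supported in $\Sigma\cap F^\perp$.

Let $u$ be a smooth function on $SX$ with $u(\lambda v)=\lambda^ju(v)$ for $|\lambda|=1$. If $j\neq1$, then $\int\bar Zu\,d\mu=0$ by circle invariance. If $j=1$, extend $u$ to a locally Lipschitz function on $T^{1,0}X$ by $u(\lambda v)=\lambda u(v)$. Then $(\bar Zu)(\lambda v)=|\lambda|^2(\bar Zu)(v)$ and
$$\partial_{\bar z}\left(u(f')\right)=(\bar Zu)(f')+O(|\nabla f'|).$$
Multiplying by $G$, integrating by parts and using \eqref{Small}, we again get $\int\bar Zu\,d\mu=0$. By Fourier expansion and conjugation, $\int(Z+\bar Z)u\,d\mu=0$ for every smooth $u$. Thus $\mu$ is a null measure. Its support lies in both $F$ and $F^\perp$, which is impossible.
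\end{proof}

We can now prove a Schwarz lemma for the volume form transverse to $F$.

\subsection*{Proposition 5.2}
Let $g$ be a plurinegative metric that is a constant multiple of $h$ on $F$ and makes $F$ orthogonal to $F^\perp$. Write $\det(g|_{F^\perp})=e^\varphi\det(h|_{F^\perp})$, and suppose that $\tr_g(\theta+\ddb\varphi)\leq A$ for some $A\geq1$. Then
$$\cB(f):=\cG_\theta(f)+\av_1(\varphi\circ f) \ \geq \ -m\log A-C$$
for every disc of finite area, where $C$ depends only on $(X,h)$. In particular, $\varphi\geq-m\log A-C$.

\begin{proof}
For $0<\delta\leq1$, consider $\cF_\delta=\cB-\log(1+N)+\delta\cA_g$ on all discs of finite area. By \eqref{E4}, Lemma 3.1 applies to $\cF_\delta/\delta$. Let $f$ be a minimizer, and let $c(\delta)\leq\max\varphi$ be the minimum.

Let $\phi_a$ be an automorphism of $\D$ with $\phi_a(0)=a$. Then $f\circ\phi_a$ has the same area as $f$. Averaging the Green and Poisson kernels shows that the mean of $\cB(f\circ\phi_a)$ over $|a|=r$ is $\cB(f)-\cG_\theta(f_r)$. Minimality therefore gives $\cG_\theta(f_r)\leq\log(1+N(f))$. By Lemma 5.1, $N(f)\leq C_2$.

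Choose a $g$--frame consisting of a frame $s_1,\dots,s_m$ of $f^*F^\perp$ and a parallel frame of $f^*F$. Since $F$ is flat, the function $u=\log\det(\langle s_i,s_j\rangle)_{i,j\leq m}$ satisfies $u_{z\bar z}=\theta[f']$. It equals $-\varphi\circ f$ on $\partial\D$, so $u(0)=-\cB(f)$. Along $F_j$, the vector $f'(0)$ varies holomorphically in a fixed tangent space, with derivative $s_j(0)$. By the arithmetic--geometric mean inequality,
$$\square\log(1+N)\geq\frac{\sum_{j\leq m}|s_j(0)|^2}{(1+C_2)^2}\geq\frac{e^{-\cB(f)/m}}{(1+C_2)^2}.$$
Now Lemma 3.2 gives
\begin{equation}\label{Det}
e^{-\cB(f)/m}\leq(1+C_2)^2\left(A+\delta n+C_g\,\delta\cA_g(f)\right),
\end{equation}
where $C_g\geq 0$ is such that $\varrho(g)\leq C_g\,g$.

We have $\delta\cA_g(f)\leq\max\varphi+\log(1+C_2)-\cB(f)$. Hence \eqref{Det} bounds $\cB(f)$ from below independently of $\delta$, and $c(\delta)$ decreases to a finite limit as $\delta\searrow0$. It follows that
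$$\tfrac12\delta\cA_g(f)\leq c(\delta)-c(\delta/2)\to0.$$
Returning to \eqref{Det}, we find that $\lim c(\delta)\geq-m\log A-(2m+1)\log(1+C_2)$. Every disc of finite area satisfies $\cB+\delta\cA_g\geq c(\delta)$, so the estimate follows on letting $\delta\searrow0$. Constant discs give the bound on $\varphi$.
\end{proof}

The proof of Theorem 1.2 uses the following known results on a compact Hermitian manifold $(X,\omega)$.
\begin{itemize}
\item[(A)] If $u$ is a continuous function on any complex manifold, then the infimum of $\av_1(u\circ f)$ over closed discs with $f(0)=x$ is plurisubharmonic in $x$, or identically $-\infty$ (Poletsky--Rosay \cite{Rosay}).
\item[(B)] If $\theta+\ddb V\geq0$ with $V$ bounded, then $K_X$ is nef: for each $t>0$ there is a smooth $u$ with $\theta+t\omega+\ddb u>0$ (Demailly \cite{Demailly}).
\item[(C)] Given a Hermitian metric $\gamma$, a smooth volume form $dV$ and $\lambda>0$, the equation $(\gamma+\ddb u)^n=e^{\lambda u}dV$ has a smooth solution with $\gamma+\ddb u>0$ (Cherrier \cite{Cherrier}).
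\item[(D)] If $u$ is smooth, $|u|\leq A$ and $0\leq\gamma\leq A\omega+\ddb u$, then the integrals $\int_X\gamma^j\wedge\omega^{n-j}$ are bounded in terms of $A$ (Chern--Levine--Nirenberg \cite{CLN}).
\item[(E)] Let $\beta$ be a smooth real $(1,1)$--form with $\int_X\beta\wedge\Omega\geq0$ for every smooth positive definite $(n-1,n-1)$--form $\Omega$ with $\partial\bar\partial\Omega=0$. Then $\beta+\ddb u\geq0$ for some distribution $u$ (Lamari \cite[Lemme 3.3]{Lamari}).
\item[(F)] If $X$ carries a K\"ahler current, then it is in the Fujiki class $\mathcal{C}$ \cite{DP}. If it also carries a pluriclosed metric, then it is K\"ahler (Chiose \cite{Chiose1}).
\item[(G)] If $X$ is K\"ahler and $c_1(K_X)$ contains a K\"ahler current, then $X$ is projective of general type \cite{JS}. If, in addition, $X$ has no rational curves, then $K_X$ is ample \cite[Lemma 2.1]{DT}.
\end{itemize}

\subsection*{Proof of Theorem 1.2}
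\textit{Step 1: $K_X$ is nef.} Apply Proposition 5.2 with $g=h$ and $\varphi=0$. It shows that $V(x):=\inf_{f(0)=x}\cG_\theta(f)$, taken over closed discs, is bounded. On the complement of the zero section in $K_X^{-1}$, the function $\log|\xi|^2$ has complex Hessian $\theta$. By Jensen's formula, its disc envelope is $\log|\xi|^2+V$. So $\theta+\ddb V\geq0$ by (A), and $K_X$ is nef by (B).

\textit{Step 2: bounded potentials.} By (C), for $0<t\leq1$ there are metrics
$$g_t=\theta+t\omega+\ddb\varphi_t,\hspace{1cm}g_t^n=t^ke^{\varphi_t}\omega^n.$$
They are plurinegative. We claim that $\varphi_t$, lifted to $\widetilde X$, is invariant under $\C^k$. The deck group acts unitarily on the span of the $E_a$, so $\varphi_t(a\cdot x)-\varphi_t(x)$ attains its maximum over $x\in\widetilde X$ and $|a|\leq1$. Both functions of $x$ solve the same equation, so this maximum is nonpositive by the maximum principle. Replacing $a$ by $-a$ proves the claim.

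Hence $F$ lies in the kernel of $\theta+\ddb\varphi_t$, and $\det(g_t|_{F^\perp})=e^{\varphi_t}\det(h|_{F^\perp})$. Proposition 5.2 applies with $A=n$ and bounds $\varphi_t$ from below. At a maximum of $\varphi_t$ we have $g_t\leq\theta+\omega$, which bounds it from above. Thus
\begin{equation}\label{Bounded}
|\varphi_t|\leq C\qquad\text{for }0<t\leq1.
\end{equation}

\textit{Step 3: the splitting.} Let $\alpha=\ii\sum_a\pi^a\wedge\bar\pi^a$, which descends to $X$. Put $\omega_\perp=\omega-\alpha$ and $\sigma^a=d\pi^a$. Call a form \textit{basic} if it is $\C^k$--invariant and its contractions with $F$ and $\bar F$ vanish. The forms $\omega_\perp$, $g_t-t\omega$ and the $(2,0)$--forms $\sigma^a$ are basic. So is
$$\Xi:=-\ddb\omega_\perp=\sum_a\sigma^a\wedge\bar\sigma^a-\ddb\omega.$$
Both $\sum_a\sigma^a\wedge\bar\sigma^a$ and $-\ddb\omega$ are nonnegative on complex $2$--planes. We claim that $\Xi=0$. This is clear if $m=1$, so let $m\geq2$.

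A basic form of degree greater than $2m$ vanishes. Each term of $d\alpha$ contains some $\sigma^a$ or $\bar\sigma^a$, so $\bar\partial\omega_\perp\wedge(g_t-t\omega)^{m-2}\wedge d\alpha=0$. Since $g_t-t\omega$ is closed, Stokes' theorem gives
$$\int_X\Xi\wedge(g_t-t\omega)^{m-2}\wedge\alpha^k=0.$$
By \eqref{Bounded} and (D), it follows that $\int_X\Xi\wedge g_t^{m-2}\wedge\alpha^k=O(t)$.

Diagonalize $g_t$ in an $h$--unitary frame of $F^\perp$, with eigenvalues $\lambda_i$. Let $\Xi_{ij}\geq0$ be the components of $\Xi$ on the coordinate $2$--planes, and let $\tr\Xi$ be their sum. The last integrand is a positive constant times
$$e^{\varphi_t}\sum_{i<j}\frac{\Xi_{ij}}{\lambda_i\lambda_j}\,\omega^n \ \geq \ \frac1C\,\frac{\tr\Xi}{(\tr_\omega g_t)^2}\,\omega^n.$$
By H\"older's inequality and (D),
$$\left(\int_X(\tr\Xi)^{1/3}\omega^n\right)^3\leq\left(\int_X\frac{\tr\Xi}{(\tr_\omega g_t)^2}\,\omega^n\right)\left(\int_X\tr_\omega g_t\ \omega^n\right)^2=O(t).$$
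So $\tr\Xi=0$, and hence $\Xi=0$. Therefore $\omega$ is pluriclosed and the $\pi^a$ are closed.

Write $\pi^a=dz^a$ on $\widetilde X$. The map $z:\widetilde X\to\C^k$ is an equivariant holomorphic submersion whose fibers are tangent to $F^\perp$. With $M=z^{-1}(0)$, the action gives a holomorphic isometry $\C^k\times M\to\widetilde X$.

\textit{Step 4: $X$ is K\"ahler.} The form $\beta:=\theta+\alpha$ is closed, and $(g_t+\alpha)^n\geq e^{\varphi_t}\omega^n$. By \eqref{Bounded} and (D),
\begin{equation}\label{Volume}
\int_X\beta^n=\lim_{t\to0}\int_X(g_t+\alpha)^n>0.
\end{equation}
Let $\Omega$ be as in (E), normalized by $\int_X\omega\wedge\Omega=1$. For $\lambda>0$, use (C) to solve
$$\gamma=\beta+t\omega+\ddb u>0,\hspace{1cm}\gamma^n=e^{\lambda u}\,\omega\wedge\Omega.$$
At a maximum of $u$ we have $\gamma\leq\beta+\omega$, and at a minimum of $u-\varphi_t$ we have $\gamma\geq g_t+\alpha$. Hence $|u|\leq C(\lambda,\Omega)$, independently of $t$. By (D) and $\partial\bar\partial\omega=\partial\bar\partial\Omega=0$, the integrals of $\gamma^n$, $\gamma^{n-1}\wedge\omega$ and $\gamma\wedge\Omega$ converge as $t\to0$ to the same integrals with $\beta$ in place of $\gamma$.

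Since $\omega\leq(\tr_\gamma\omega)\gamma$, the Cauchy--Schwarz inequality gives
$$n\left(\int_X\gamma\wedge\Omega\right)\left(\int_X\gamma^{n-1}\wedge\omega\right)\geq\left(\int_Xe^{\lambda u/2}\,\omega\wedge\Omega\right)^2.$$
As $\ddb u\geq-C\omega$, we have $\int_X(\sup u-u)\,\omega\wedge\Omega\leq C_\Omega$, independently of $\lambda$ and $t$. By Jensen's inequality, the right side above is at least
$$e^{\lambda\sup u-\lambda C_\Omega}\geq e^{-\lambda C_\Omega}\int_X\gamma^n.$$
Letting $t\to0$ and then $\lambda\to0$, we obtain
$$n\left(\int_X\beta\wedge\Omega\right)\left(\int_X\beta^{n-1}\wedge\omega\right)\geq\int_X\beta^n>0,$$
and both factors on the left are nonnegative. So $\int_X(\beta-c\,\omega)\wedge\Omega\geq0$ for some $c>0$ independent of $\Omega$. By (E), the class of $\beta$ contains a K\"ahler current, and by (F), $X$ is K\"ahler. This completes the proof of (i).

\textit{Step 5: the numerical dimension.} We have $\theta^{m+1}=0$ and $\alpha^{k+1}=0$ pointwise. By \eqref{Volume}, $\int_X\theta^m\wedge\alpha^k>0$. Hence $\operatorname{nd}(K_X)=m=n-k$, which together with Step 3 proves (ii). If $k=0$, then $\beta=\theta$, so $c_1(K_X)$ contains a K\"ahler current. Since $X$ has no rational curves, (iii) follows from (G). \hfill $\Box$

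\subsection*{Proof of Theorem 1.1}
If $k\geq1$ in Theorem 1.2, then the holomorphic sectional curvature vanishes in some direction at every point. So quasi-negativity forces $k=0$, and Theorem 1.2(iii) applies. \hfill $\Box$

\subsection*{Proof of Corollary 1.3}
The first statement follows from Theorem 1.2(i). For the second, suppose that $k\geq1$. Then $\widetilde X$ is noncompact, so $\pi_1(X)$ is infinite. Also $T^{1,0}X$ has the flat summand $F\neq0$, so $\int_Xc_n(X)=0$. \hfill $\Box$

\begin{thebibliography}{99}

\bibitem{Bony} J.-M. Bony, \textit{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969).

\bibitem{BS} K. Broder and J. Stanfield, \textit{A general Schwarz lemma for Hermitian manifolds}, arXiv:2309.04636.

\bibitem{CLN} S.-S. Chern, H. Levine and L. Nirenberg, \textit{Intrinsic norms on a complex manifold}, in Global Analysis, Univ. Tokyo Press, 1969.

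\bibitem{Cherrier} P. Cherrier, \textit{\'Equations de Monge--Amp\`ere sur les vari\'et\'es hermitiennes compactes}, Bull. Sci. Math. \textbf{111} (1987).

\bibitem{Chiose1} I. Chiose, \textit{Obstructions to the existence of K\"ahler structures on compact complex manifolds}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem{Chiose2} I. Chiose, \textit{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. \textbf{26} (2016).

\bibitem{CG} K. Clancey and I. Gohberg, \textit{Factorization of Matrix Functions and Singular Integral Operators}, Birkh\"auser, 1981.

\bibitem{Demailly} J.-P. Demailly, \textit{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem{DP} J.-P. Demailly and M. P\u{a}un, \textit{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004).

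\bibitem{DT} S. Diverio and S. Trapani, \textit{Quasi-negative holomorphic sectional curvature and positivity of the canonical bundle}, J. Differential Geom. \textbf{111} (2019).

\bibitem{Forstneric} F. Forstneri\v{c}, \textit{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. \textbf{11} (2007).

\bibitem{HLWZ} G. Heier, S. Lu, B. Wong and F. Zheng, \textit{Reduction of manifolds with semi-negative holomorphic sectional curvature}, Math. Ann. \textbf{372} (2018).

\bibitem{JS} S. Ji and B. Shiffman, \textit{Properties of compact complex manifolds carrying closed positive currents}, J. Geom. Anal. \textbf{3} (1993).

\bibitem{Lamari} A. Lamari, \textit{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier \textbf{49} (1999).

\bibitem{LS} M.-C. Lee and J. Streets, \textit{Complex manifolds with negative curvature operator}, arXiv:1903.12645.

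\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang and X. Zhou, \textit{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem{Nguyen} N.-C. Nguyen, \textit{The complex Monge--Amp\`ere type equation on compact Hermitian manifolds and applications}, Adv. Math. \textbf{286} (2016).

\bibitem{OpenAI} OpenAI, \textit{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.

\bibitem{Popovici} D. Popovici, \textit{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016).

\bibitem{QT1} X. Qin and Y. Tian, \textit{Chern holomorphic sectional curvature: canonical ampleness, rigidity, and flatness counterexamples}, arXiv:2609.25762.

\bibitem{QT2} X. Qin and Y. Tian, \textit{Brody hyperbolicity, canonical ampleness, and subvarieties of general type}, arXiv:2611.41453.

\bibitem{Rosay} J.-P. Rosay, \textit{Poletsky theory of disks on holomorphic manifolds}, Indiana Univ. Math. J. \textbf{52} (2003).

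\bibitem{ST} J. Streets and G. Tian, \textit{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010).

\bibitem{Tang} K. Tang, \textit{Hermitian manifolds with nonpositive holomorphic sectional curvature}, arXiv:2607.23246.

\bibitem{TY} V. Tosatti and X. Yang, \textit{An extension of a theorem of Wu--Yau}, J. Differential Geom. \textbf{107} (2017).

\bibitem{Wan} X. Wan, \textit{Positivity of the canonical bundle and Hermitian metrics with quasi-negative holomorphic sectional curvature}, arXiv:2610.08111.

\bibitem{WY1} D. Wu and S.-T. Yau, \textit{Negative holomorphic curvature and positive canonical bundle}, Invent. Math. \textbf{204} (2016).

\bibitem{WY2} D. Wu and S.-T. Yau, \textit{A remark on our paper ``Negative holomorphic curvature and positive canonical bundle''}, Comm. Anal. Geom. \textbf{24} (2016).

\bibitem{YZ} X. Yang and F. Zheng, \textit{On real bisectional curvature for Hermitian manifolds}, Trans. Amer. Math. Soc. \textbf{371} (2019).

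\bibitem{P1} \textit{Compact K\"ahler manifolds with semi-negative holomorphic sectional curvature}, arXiv:2612.42717.

\bibitem{P2} \textit{Compact K\"ahler manifolds with nonpositive holomorphic sectional curvature}, arXiv:2612.42748.

\end{thebibliography}

\end{document}
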